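\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hF}{F^{1,0}}
\newcommand{\splin}{\mathrm{SL}_2(\mathbb{R})}
\newcommand{\genlin}{\mathrm{GL}_2^+(\mathbb{R})}

\title{A Zero Third Lyapunov Exponent Implies the Eierlegende Wollmilchsau or the Ornithorynque}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an $\splin$-orbit closure of translation surfaces of genus at least three has at least three positive Kontsevich-Zorich exponents, unless it is generated by the Eierlegende Wollmilchsau or the Ornithorynque. This was known in genus three and in rank at least two. We reduce the problem to a single horizontally periodic surface and expand the differentials of its Forni subspace in flat plumbing coordinates. Every coefficient of the expansion must be an exact form. Together with a search for transverse cylinders, this excludes all configurations.
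\end{abstract}

\tableofcontents

\section{Introduction}

The Kontsevich-Zorich spectrum $1=\lambda_1>\lambda_2\geq\dots\geq\lambda_g\geq0$ of an orbit closure of genus $g$ translation surfaces governs the deviation of ergodic averages of straight-line flows \cite{Zo}. For strata, no exponent vanishes. At the other extreme are two square-tiled surfaces with $\lambda_2=0$: the Eierlegende Wollmilchsau in genus three and the Ornithorynque in genus four \cite{Fo,FMZ1}. Their Teichm\"uller curves are the families $y^d=x(x-1)(x-t)$ with $d=4$ and $d=6$. By the work of M\"oller \cite{Mo}, Aulicino \cite{Au1}, and Aulicino and Norton \cite{AN}, no other orbit closure has $\lambda_2=0$.

The next condition, $\lambda_3=0$, has been understood in two situations. Aulicino, Benirschke and Norton \cite{ABN}, following \cite{Au2,BHM}, showed that in genus three it characterizes the Eierlegende Wollmilchsau. Apisa \cite{Ap} showed that it cannot hold in rank at least two. We treat every genus and every rank.

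\begin{theorem}\label{Main}
Let $\cM$ be an orbit closure in genus $g\geq3$ with $\lambda_3=0$. Then $\cM$ is the Teichm\"uller curve of the Eierlegende Wollmilchsau or of the Ornithorynque.
\end{theorem}

For $g=3$ this is the main theorem of \cite{ABN}. For $g=4$ it says that two zero exponents characterize the Ornithorynque, and for $g\geq5$ it says that $\lambda_3$ is always positive. It also shows that the Jacobians over any other Teichm\"uller curve of genus $g\geq3$ have a fixed part of dimension at most $g-3$. One cannot replace $\lambda_3$ by $\lambda_4$, since infinitely many orbit closures in genus four have a zero exponent (see \cite[\S1]{ABN}).

We use the classification of orbit closures with $\lambda_2=0$, but not the theorems of \cite{ABN} or \cite{Ap}. Our starting point is that exactly two positive exponents force a cylinder decomposition whose core curves span a plane in homology. There the Forni subspace accounts for every holomorphic differential on the components of the degenerate surface. The dual graphs that occur generalize Cases 1 to 4 of \cite{ABN}, but their vertices now have arbitrary genus.

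Two ingredients exclude these graphs. The first is an expansion of the Forni differentials in the flat plumbing coordinates of \cite{AN}. It is a form of the jump problem of \cite{HN}. Because all periods are constant, each coefficient is the differential of a meromorphic function with prescribed poles, and no Cauchy kernel is needed. Carried as far as the sixth order, the expansion bounds the genus of the components and often determines their equations. The second ingredient is the criterion of \cite[\S4]{ABN} that forbids certain transverse cylinders. We find such cylinders by extending the window argument of \cite[\S5]{AN} and \cite[\S8]{ABN}.

Section~\ref{Prelim} fixes notation and states the results that we quote. Section~\ref{Asymp} develops the expansion. In Section~\ref{MainSect} we reduce Theorem~\ref{Main} to four cases, which are excluded in Sections~\ref{Case14}, \ref{Case2} and \ref{Case3}.

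\section{Preliminaries}\label{Prelim}

\subsection{Flat Geometry and Degenerate Surfaces}

Let $(X,\omega)$ be horizontally periodic, with cylinders $C_e$ of circumference $w_e$ and modulus $m_e$ (height over circumference). A \emph{spine} is a connected component of the union of the horizontal saddle connections. Attaching half-infinite cylinders to a spine and filling in the punctures gives a compact Riemann surface $X_v$ of genus $g_v$, called a \emph{part}. On it, $\omega$ has simple poles at the punctures, which we call \emph{nodes}.

The \emph{dual graph} $\Gamma$ has a vertex for each part and an edge for each cylinder. It has no separating edge, and a bivalent vertex has positive genus. Its first Betti number $h$ is the dimension of the span of the core curves, and $\sum g_v=g-h$.

A \emph{flat coordinate} at a node is a coordinate $x$ in which $\omega=r\,dx/x$. It is unique up to a constant factor. Let $X_t$ be obtained from $X$ by multiplying all heights by $t$, and put $s=e^{-2\pi t}$. Then $X_t$ is obtained from the parts by the identifications
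\begin{equation}\label{plumb}
xy=c_es^{m_e},
\end{equation}
where $x,y$ are flat coordinates at the two ends of $C_e$ \cite[Lem.~2.1]{AN}. If $|x|=|y|=1$ on the spines, then $|c_e|=1$. We freely rescale flat coordinates, which changes only the $c_e$. We also replace $s$ by a power so that a chosen modulus becomes $1$.

We write $[x^k]\varphi$ for a Laurent coefficient. By the residue theorem, a function $\varphi$ on a part with poles only at the nodes satisfies $\sum r\,[x^0]\varphi=0$, the sum being over the nodes. We will also use the elementary fact that if $u=y^{-1}+b_2y^2+b_3y^3+b_4y^4+\cdots$, then
\begin{equation}\label{invert}
-\frac{dy}{y}=\bigl(1+3b_2u^{-3}+4b_3u^{-4}+5b_4u^{-5}+O(u^{-6})\bigr)\frac{du}{u}.
\end{equation}

\subsection{Dynamics}\label{Dyn}

We regard orbit closures as $\genlin$-invariant. By \cite{EM,EMM}, an orbit closure $\cM$ is linear in period coordinates and carries a natural ergodic measure on its unit area locus. Let $p(T\cM)$ be the image of its tangent bundle in absolute cohomology. Its dimension is twice the \emph{rank} of $\cM$. We use the following results.

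\begin{enumerate}
\item[(D1)] \cite{AEM,FMZ2} The Hodge bundle is a sum of irreducible flat pieces. The \emph{Forni subspace} $F$, its maximal invariant isometric subbundle, is flat, and every piece of $F^\perp$ has a positive exponent. Moreover $F$ has a Hodge decomposition, which is constant along almost every orbit.
\item[(D2)] \cite[\S1]{Fi} Neither $p(T\cM)$ nor its Galois conjugates have a zero exponent. A piece of $F^\perp$ with a zero exponent has at least two positive exponents. (This is read off from the list of groups and representations in \cite[Thm.~1.1]{Fi}.)
\item[(D3)] \cite{Wr} The bundle $p(T\cM)$ is defined over a real number field $K$, the field of definition of $\cM$. Its Galois conjugates are irreducible and pairwise non-isomorphic, hence symplectically orthogonal.
\item[(D4)] \cite{SW} $\cM$ contains a horizontally periodic surface.
\item[(D5)] \cite[Thm.~1.3]{AN} If $g\geq2$ and $\lambda_2=0$, then $\cM$ is generated by the Eierlegende Wollmilchsau or the Ornithorynque.
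\end{enumerate}

\section{Asymptotics of the Forni Subspace}\label{Asymp}

\subsection{The Holomorphic Forni Subspace}

Let $\hF(X,\omega)\subset H^1(X,\bC)$ be the space of classes that are holomorphic on every surface in the $\genlin$-orbit of $(X,\omega)$. Its dimension is upper semicontinuous. Hence, by (D1), it is at least $\frac12\dim F$ at \emph{every} point of $\cM$.

The Hodge norm of a class in $\hF$ is constant along the orbit, whereas the extremal length of the core curve of a cylinder can be made arbitrarily small. Therefore $\hF$ vanishes on the core curve of every cylinder, in every direction \cite[Lem.~4.4]{Au2}.

For a horizontally periodic surface this gives $\dim\hF\leq g-h$. We call the surface \emph{saturated} if equality holds. In that case $\hF$ consists of all holomorphic differentials on $X_t$ with zero periods on the horizontal core curves.

Let $\Theta$ be a holomorphic differential on the disjoint union of the parts. Let $\Theta_t$ be the differential on $X_t$ that has the same $A$-periods on the parts and zero periods on the core curves. It depends holomorphically on the plumbing parameters $c_es^{m_e}$ and converges to $\Theta$ (see \cite{Fay,HN}). On a saturated surface, \emph{all periods of $\Theta_t$ are independent of $t$}. Letting $t\to\infty$, we obtain the following version of the criterion in \cite[\S4]{ABN}.

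\begin{lemma}\label{cross}
Let $(X,\omega)$ be saturated. A non-horizontal regular closed geodesic determines a collection of arcs between nodes on each part $X_v$. The integrals of any holomorphic differential on $X_v$ over these arcs sum to zero. In particular, the geodesic cannot cross the spine of a part of positive genus exactly once.
\end{lemma}

\begin{proof}
The sum is the limit of the period of $\Theta_t$, which is zero. A single arc joins two distinct nodes, and this contradicts Abel's theorem.
\end{proof}

\subsection{The Expansion}

A \emph{stable differential} $\alpha$ has at most simple poles at the nodes, with opposite residues at the two ends of each edge. At a node we write $\alpha=(A_0+\sum_{k\geq1}A_kx^k)\,dx/x$, and call $A_k$ its $k$-th \emph{coefficient}.

\begin{proposition}\label{expand}
Let $(X,\omega)$ be saturated, and let $\varphi_0$ be a multivalued primitive of a holomorphic differential $\Theta$ on the parts. There are meromorphic functions $\varphi_\nu$, $\nu>0$, on the parts with the following properties. They have poles only at the nodes, and they vanish unless $\nu$ is a sum of moduli. If $x,y$ are the flat coordinates at the two ends of an edge $e$, in either order, then
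\begin{equation}\label{rule}
[y^{-k}]\varphi_\nu=c_e^k\,[x^k]\varphi_{\nu-km_e}\quad(k\geq1),\qquad [y^0]\varphi_\nu=[x^0]\varphi_\nu,
\end{equation}
where $\varphi_\nu=0$ for $\nu<0$. Consequently, for every stable differential $\alpha$,
\begin{equation}\label{pair}
\sum_{\rm nodes}\ \sum_{k\geq1}A_k(\alpha)\,[x^{-k}]\varphi_\nu=0.
\end{equation}
\end{proposition}

\begin{proof}
Expand $\Theta_t$ away from the nodes as a power series in the plumbing parameters, and collect the powers of $s$ to get $\Theta_t=\Theta+\sum_{\nu>0}s^\nu\theta_\nu$. The periods on each part are constant, so $\theta_\nu=d\varphi_\nu$.

On the annulus $C_e$, the primitives of $\Theta_t$ coming from the two sides differ by a constant. Comparing their Laurent series by means of \eqref{plumb} gives the first relation. In particular, the poles of $\varphi_\nu$ have finite order. The sum of these constants around a cycle of $\Gamma$ is a period of $\Theta_t$, so it does not depend on $t$. We may therefore add a constant to $\varphi_\nu$ on each part so that the second relation holds.

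Finally, \eqref{pair} is the residue theorem for $\varphi_\nu\alpha$. The constant terms cancel in pairs.
\end{proof}

We say that a term $x^k$ of $\varphi_\nu$ \emph{produces} a pole of order $k$ in $\varphi_{\nu+km_e}$ at the other end of $e$. Every pole arises in this way. We refer to \eqref{pair} as \emph{pairing} $\varphi_\nu$ with $\alpha$. A differential on one part is always extended by zero to the others. If $\varphi_\nu$ has no pole on some part, we may normalize it to vanish there.

\section{Proof of the Main Theorem}\label{MainSect}

We will deduce Theorem~\ref{Main} from a statement about a single surface.

\begin{theorem}\label{Tech}
Let $(X,\omega)$ be horizontally periodic of genus $g\geq3$, with $h=2$. Assume that after scaling, one of the following holds:
\begin{itemize}
\item the $w_e$ are rational, or
\item the $w_e$ lie in a real quadratic field and $\sum m_ew_ew_e'=0$, where $w_e'$ is the Galois conjugate.
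\end{itemize}
Then $(X,\omega)$ is not saturated.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Main}]
Suppose that $\lambda_3=0$ and that $\cM$ is neither of the two Teichm\"uller curves. At most one positive exponent occurs outside $p(T\cM)$. By (D1) and (D2), $F^\perp$ has no zero exponent, so $\dim F^\perp\leq4$. Thus $\dim\hF\geq g-2$ everywhere on $\cM$, and $h\leq2$ for every horizontally periodic surface in $\cM$. It suffices to find one with $h=2$ that satisfies the assumption of Theorem~\ref{Tech}.

Let $T$ be the plane spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. On a horizontally periodic surface, $\operatorname{Im}\omega$ is Poincar\'e dual to $\pm\sum m_ew_e\gamma_e$, where the $\gamma_e$ are the core curves. So if $h=1$, the dual of each core curve lies in $T$. By (D2) and (D3), either $K=\bQ$, or $K$ is quadratic and $\cM$ has rank one.

\emph{Suppose that $K$ is quadratic.} Take a horizontally periodic surface in $\cM$. Here $T=p(T\cM)$ meets its conjugate $T'$ trivially, so it contains no nonzero rational class. Hence $h=2$. Some $K$-rational class in $T$ takes values proportional to $w_e$ on the $\gamma_e$. Its conjugate is orthogonal to $\operatorname{Im}\omega$, which gives $\sum m_ew_ew_e'=0$. (This is the flux relation of \cite{Mc}.)

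\emph{Suppose that $K=\bQ$.} Up to scaling, square-tiled surfaces are dense in $\cM$. Choose one outside the two Teichm\"uller curves. By (D5), it has $\dim\hF=g-2$. Over its Teichm\"uller curve we have $T^\perp=W\oplus F$, where now $F_\bC=\hF\oplus\overline{\hF}$ and $W$ has rank two. The Hodge structure on $W$ is not constant. By the theorems of the fixed part and of semisimplicity \cite{De}, the monodromy of $W$ is therefore Zariski dense in $\mathrm{SL}_2$.

We claim that $W$ is defined over $\bQ$. Any Galois conjugate $W'$ of $W_\bC$ is an irreducible, self-dual, two-dimensional representation of multiplicity one in $T^\perp_\bC$. If $W'\neq W_\bC$, then $W'\subset F_\bC$ is unitary, so it is isomorphic to its complex conjugate. By multiplicity one, $W'$ is then real. But a compact subgroup of $\splin$ is abelian, contradicting irreducibility. This proves the claim.

Thus $W$ comes from a non-isotrivial family of elliptic curves over a finite cover of the Teichm\"uller curve. Its $j$-invariant has a pole at some cusp, where the multitwist acts non-trivially on $W$. If that cusp had $h=1$, the multitwist would act trivially on $T^\perp$. So $h=2$, and the circumferences are commensurable.
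\end{proof}

It remains to prove Theorem~\ref{Tech}. From now on, $(X,\omega)$ satisfies its hypotheses and we assume, for a contradiction, that it is saturated. After bivalent vertices are suppressed, $\Gamma$ is a figure eight or a theta graph. This gives the four cases of Table~\ref{Cases}, numbered as in \cite{ABN}. They are excluded by Propositions~\ref{P1}, \ref{P2}, \ref{P3} and \ref{P4}.

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c}
Case & Shape of $\Gamma$ & Bivalent vertices\\ \hline
1 & figure eight & none\\
2 & theta graph & none\\
3 & figure eight & at least one\\
4 & theta graph & at least one
\end{tabular}
\caption{The dual graphs with $h=2$. In each case $\sum g_v=g-2\geq1$.}
\label{Cases}
\end{table}

\section{Cases 1 and 4}\label{Case14}

\subsection{Case 1}

\begin{proposition}\label{P1}
Case 1 does not occur.
\end{proposition}

\begin{proof}
There are two cylinders and one spine, and the part has positive genus. If the top of each cylinder were glued only to the bottom of the other, there would be two spines. So some saddle connection lies on both boundaries of one cylinder. A segment in that cylinder from the saddle connection to itself contradicts Lemma~\ref{cross}.
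\end{proof}

\subsection{Bivalent Vertices}

Let $v$ be a bivalent vertex. Denote the nodes of $X_v$ by $p,q$, and the other ends of these edges by $p',q'$. Let $Z$ be the union of the other parts.

\begin{lemma}\label{bival}
The two cylinders at $v$ have the same modulus, which we normalize to $1$. The part $X_v$ has an involution $\iota_v$ with rational quotient that exchanges $p,q$ and negates $\omega$. Choose flat coordinates with
$$x_q=x_p\circ\iota_v,\qquad x_py_{p'}=s,\qquad x_qy_{q'}=-s.$$
Then there is a function $u$ on $Z$ with equal values at the two ends of each edge within $Z$, whose only poles are $p'$ and $q'$, and such that $u=y^{-1}+O(y^2)$ at both.
\end{lemma}

\begin{proof}
Normalize the smaller modulus to $1$, and let $\Theta$ be supported on $X_v$. Then $\varphi_1$ has at most simple poles at $p',q'$. It cannot have exactly one pole. Otherwise the part containing the pole would be rational, hence not bivalent, and would lie on the unique cycle of $\Gamma-v$. The function $\varphi_1$ would be injective on this part and constant on all others, which violates \eqref{rule} along the cycle.

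Hence the moduli agree, and $\Theta$ vanishes at $p$ if and only if it vanishes at $q$. So $h^0(p+q)=2$, which gives $\iota_v$. The even part of $\omega$ descends to a holomorphic differential on $\bP^1$, so it is zero.

Take $\Theta$ with $\varphi_0=x_p+\cdots$, and let $u=\varphi_1$, normalized to vanish on $X_v$. Then $u=y^{-1}+l_py+\cdots$ at $p'$ and $u=y^{-1}+l_qy+\cdots$ at $q'$. On $X_v$, the function $\varphi_2$ has principal parts $l_px_p^{-1}$ and $-l_qx_q^{-1}$. Pairing with $\Theta$ gives $l_p+l_q=0$. The residue theorem for $u^2\omega$ on $Z$ gives $l_p=l_q$.
\end{proof}

\subsection{Case 4}

\begin{proposition}\label{P4}
Case 4 does not occur.
\end{proposition}

\begin{proof}
In a theta graph, $p'$ and $q'$ lie on different parts. So $u$ has degree one on the part containing $p'$, which is therefore rational and trivalent. On it, $\omega$ is proportional to $(u-c)\,du/((u-u_1)(u-u_2))$. By \eqref{invert}, we have $u(u-c)/((u-u_1)(u-u_2))=1+O(u^{-3})$. The numerator then equals the denominator, and $\omega$ has only two poles on this part, a contradiction.
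\end{proof}

\section{Case 2}\label{Case2}

\begin{proposition}\label{P2}
Case 2 does not occur.
\end{proposition}

There are two parts $X_a,X_b$, and we may assume $g_a\geq g_b$, so that $g_a\geq1$. There are three cylinders $C_0,C_1,C_2$, with $w_1+w_2=w_0=1$. We write $x$ for flat coordinates on $X_a$ and $y$ for those on $X_b$.

\subsection{Transverse Cylinders}

\begin{lemma}\label{window2}
None of the following can hold:
\begin{enumerate}
\item[(a)] $g_b=0$;
\item[(b)] $g_a=g_b=1$;
\item[(c)] $g_b=1$ and $m_0>2m_1=2m_2$;
\item[(d)] $g_a=2$ and $m_0=2m_1=2m_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta_e\in\bR/\bZ$ be the horizontal coordinate on $C_e$ divided by $w_e$. Fix $i\in\{1,2\}$. Let $P,P'$ be regular points on different spines, both on the boundary of $C_i$, with $P$ on its bottom. A closed geodesic through $P$ and $P'$ that crosses $C_0$ and $C_i$ once exists if there is $\tau\in\bR$ with
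$$\vartheta_i(P')-\vartheta_i(P)=\tau m_i,\qquad \vartheta_0(P)-\vartheta_0(P')=\tau m_0\pmod 1.$$
Lemma~\ref{cross} forbids this. Hence $m_0/m_i$ is rational, say $k_i/l_i$ in lowest terms, and the function $D=k_i\vartheta_i+l_i\vartheta_0$ has disjoint images on the two spines.

Let $n_i^a,n_i^b$ be the numbers of saddle connections of the two spines on the boundary of $C_i$. On each of them $D$ has slope $k_i/w_i+l_i$. Looking at the longest ones, we get
\begin{equation}\label{ineq}
(k_i+l_iw_i)\Bigl(\frac1{n_i^a}+\frac1{n_i^b}\Bigr)\leq1.
\end{equation}
Euler's formula gives $n_1^v+n_2^v\leq4g_v+2$. This excludes (a). It also excludes (c), where $k_i\geq3$ and some $n_i^b\leq3$.

Next, \eqref{ineq} implies $4(k_i+l_iw_i)\leq n_i^a+n_i^b$, and so $\sum_i(k_i+l_iw_i)\leq g_a+g_b+1$. In (b) and (d) this forces equality throughout. With $k=1$ in (b) and $k=2$ in (d), we get $g_a=g_b=k$, $m_0=km_1=km_2$ and $n_i^a=n_i^b=2(k+w_i)$. Hence $w_i=\frac12$ and $n_i^a=n_i^b=N:=2k+1$.

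All saddle connections now have the same length, and $D$ maps those of one spine onto one and the same half circle. So rotating $C_1,C_2$ by $1/N$ and $C_0$ by $-k/N$ defines an automorphism of each part. The quotient has two saddle connections. It is the sphere with the form $d\log(1-\xi^{-2})$, up to scale. By the Riemann-Hurwitz formula, the cover is branched only at the three nodes. The rotation numbers at $\xi=\pm1$ agree, so each part is the curve $Y^2=1-\eta^N$, where $Y=1/\xi$. The form $\omega$ is proportional to $d\eta/\eta$, and the spine is $|\eta|=1$.

Use the flat coordinates $\eta$ at the nodes of $C_1,C_2$ and $\eta^{-1/2}$ at the node of $C_0$, so that $|c_e|=1$. The primitive of $\Theta=\eta^{k-1}d\eta/Y$ begins with $\pm\eta^k/k$ at the former nodes and with $\pm2i\eta^{-1/2}$ at the latter. Start from $\Theta$ on $X_a$, and pair $\varphi_{m_0}$ with $\Theta$ on $X_b$. The result is a sum of two numbers of modulus $1/k$ and one of modulus $4$. It is not zero, a contradiction.
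\end{proof}

From now on $g_a\geq2$ and $g_b\geq1$. Normalize the smallest modulus to $1$. Since $\varphi_1$ cannot have a single simple pole on $X_b$, at least two cylinders have modulus $1$.

\subsection{Two Cylinders of Smallest Modulus}

Suppose that exactly two cylinders have modulus $1$. Label them by $\sigma=\pm$. Label the third by $*$, and let $j>1$ be its modulus.

As in Lemma~\ref{bival}, each part has an involution with rational quotient that exchanges the nodes $\pm$. For a differential on $X_a$ that does not vanish at these nodes, $\varphi_1$ is a function $u$ of degree two on $X_b$. It vanishes at $*$ and has zero constant terms at $\pm$. We scale the flat coordinates so that
$$u=y_\sigma^{-1}+\sum_{k\geq1}b_ky_\sigma^k,$$
where $b_k$ depends on $\sigma$. We do the same on $X_a$.

Holomorphic differentials are odd under the involution. So there are $\Theta',\Theta''$ on $X_a$ with primitives $\sigma x_\sigma+O(x_\sigma^2)$ and $\sigma x_\sigma^2+O(x_\sigma^3)$. Since $\Theta'$ produces a multiple of $u$, we have $c_-=-c_+$, and we rescale so that $c_\sigma=\sigma$.

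Consider the differential on $X_a$ that vanishes to order $g_a-1$ at both nodes $\pm$. It does not vanish at $*$, so its $\varphi_j$ would have a single simple pole if $j<g_a$. Hence $j\geq g_a\geq2$.

Let $\psi$ be the function $\varphi_2$ of $\Theta''$ on $X_b$. It has principal parts $\sigma y_\sigma^{-2}$ and zero constant terms. If $j=2$, it has a simple pole at $*$. If $j>2$, it has no further pole and is not a polynomial in $u$, so $g_b=1$. Thus Lemma~\ref{window2}(c),(d) shows that $*$ is not the edge of $C_0$. The residues $r_\pm$ of $\omega$ therefore have opposite signs, and
$$\rho=\frac{r_+-r_-}{r_++r_-}$$
is real with $|\rho|>1$.

For $\Theta'$, pairing $\varphi_2$ with $\Theta'$ gives $\sum_\sigma b_1=0$. The residue theorem for $u^2\omega$ gives $\sum_\sigma r_\sigma b_1=0$. So $b_1=0$ at both nodes, and the same holds on $X_a$. In particular \eqref{invert} applies, and $\psi=\sigma u^2+O(u^{-1})$ at $\pm$.

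\begin{lemma}
We have $j=2$.
\end{lemma}

\begin{proof}
Suppose $j>2$. Then $\psi$ is odd and vanishes at $*$, so $\psi^2=u^4+Qu$ with $Q\neq0$. Splitting $\omega$ into its even and odd parts shows that it is proportional to $(1+P(u)/\psi)\,du/u$, with $P$ a polynomial. By \eqref{invert}, $P=\rho u^2$ and $b_2=-\rho Q/(6(\sigma+\rho))$. For $\Theta'$, the function $\varphi_3$ on $X_a$ is $b_2x_\sigma^{-2}+O(x_\sigma^{-1})$ at $\pm$ and is regular at $*$. Pairing it with $\Theta''$ shows that $b_2$ is independent of $\sigma$, which is false.
\end{proof}

So $j=g_a=2$. Scale $y_*$ so that $\psi=y_*^{-1}+O(y_*)$. The trace and the norm of $\psi$ over $\bC(u)$ have at most a simple pole at $u=0$. With the expansions at $\pm$, this gives
\begin{equation}\label{D6}
u\psi^2-2\kappa\psi=u^5+Q_3u^2+Q_2u+Q_1,\qquad(\kappa,Q_1)\neq(0,0).
\end{equation}
Put $Y=u\psi-\kappa$, so that $Y^2=S(u):=u^6+Q_3u^3+Q_2u^2+Q_1u+\kappa^2$.

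Again $\omega$ is proportional to $(1+P/Y)\,du/u$. Here $P(0)=\kappa$, and $P$ vanishes at any multiple root of $S$. By \eqref{invert}, $P=\rho u^3+\kappa$ and
\begin{gather*}
3b_2=\frac{\kappa-\rho Q_3/2}{\sigma+\rho},\qquad 4b_3=\frac{-\rho Q_2}{2(\sigma+\rho)},\qquad 5b_4=\frac{-\rho Q_1}{2(\sigma+\rho)},\\
\psi=\sigma y_\sigma^{-2}+\bigl(\kappa+\sigma(2b_2+Q_3/2)\bigr)y_\sigma+\sigma(2b_3+Q_2/2)y_\sigma^2+\cdots.
\end{gather*}
At $*$, put $z=1/\psi$. Then \eqref{D6} gives $u=2\kappa z+Q_1z^2+O(z^3)$ and $du/Y=2(1+Q_2z^2+O(z^3))\,dz$. Since $\omega$ is proportional to $(\psi+\rho u^2)\,du/Y$, we obtain
$$\psi=y_*^{-1}+\tfrac12Q_2y_*+\cdots,\qquad u=2\kappa y_*+Q_1y_*^2+\cdots.$$

We now continue the expansion of $\Theta''$. Pairing $\varphi_3$ with $\Theta'$ gives $\sum_\sigma[y_\sigma]\psi=0$, that is,
$$\rho Q_3=(5-3\rho^2)\kappa,\qquad b_2=\tfrac12(\rho-\sigma)\kappa.$$
Pairing $\varphi_4$ with $\Theta''$ gives
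$$0=2\sum_\sigma\sigma[y_\sigma^2]\psi+[y_*]\psi=\frac{3\rho^2-5}{2(\rho^2-1)}\,Q_2.$$
The residues are proportional to $(1+\rho,1-\rho,-2)$ and the moduli are $(1,1,2)$. So the hypothesis of Theorem~\ref{Tech} says that $\rho$ is rational, or that $\rho$ is a quadratic irrational with $(1+\rho)(1+\rho')+(1-\rho)(1-\rho')+8=0$. In neither case is $\rho^2=5/3$. Hence $Q_2=0$ and $b_3=0$.

If $g_b=1$, then $S$ has a multiple root $u_0\neq0$. This gives $\kappa=-\rho u_0^3$, and then $u_0S'(u_0)-S(u_0)=5(\rho^2-1)u_0^6\neq0$, a contradiction. So $g_b=2$, and the analysis applies to both parts with the same $\rho$. We distinguish their constants by superscripts and write $Q=Q_1$.

On each part we take $\Theta'=-u\,du/Y$ and $\Theta''=-2\,du/Y$. The primitive of $\Theta''$ begins with $-4y_*$ at $*$, so $c_*=-\frac14$. The primitive of $\Theta'$ is
$$\sigma y_\sigma+a_4y_\sigma^4+a_6y_\sigma^6+\cdots\quad\text{and}\quad-2\kappa y_*^2-\tfrac23Qy_*^3+\cdots,$$
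where
$$a_4=\Bigl(\frac12-\sigma\frac{5+\rho^2}{8\rho}\Bigr)\kappa,\qquad a_6=-\sigma\Bigl(b_4+\frac Q{12}\Bigr).$$
If $\chi$ is a function on one part with poles only at the nodes, the residue theorem for $\chi\,du$ gives
\begin{equation}\label{lin}
\sum_\sigma[x_\sigma]\chi=\sum_{\rm nodes}\sum_{k\geq1}k\,[x^{-k}]\chi\,[x^k]u.
\end{equation}
This is what the linear terms of $\chi$ at $\pm$ contribute, one order later, to the pairing with $\Theta'$ on the other part. Three pairings now finish the argument.

\emph{Order four.} Start from $\Theta'$ on $X_a$. Then $\varphi_1=u^b$, and $\varphi_2$ is constant. The function $\varphi_3$ has principal parts $b_2^bx_\sigma^{-2}$ and $-\frac12\kappa^bx_*^{-1}$ on $X_a$. Pairing $\varphi_4$ with $\Theta'$ on $X_b$ and using \eqref{lin} gives
$$0=4\sum_\sigma a_4^aa_4^b+\tfrac12\kappa^a\kappa^b+\Bigl(2\sum_\sigma b_2^ab_2^b-\kappa^a\kappa^b\Bigr)=4\sum_\sigma a_4^aa_4^b+(\rho^2+\tfrac12)\kappa^a\kappa^b.$$
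This is a positive multiple of $\kappa^a\kappa^b$. By symmetry we may assume $\kappa^a=0$, so that $Q^a\neq0$.

\emph{Order five.} Start from $\Theta'$ on $X_b$. Then $\varphi_2,\varphi_3$ are constant, and $\varphi_4$ has principal parts $a_4^bx_\sigma^{-4}$ and $-\frac18\kappa^bx_*^{-2}$ on $X_a$. On $X_b$, the function $\varphi_5$ has the terms $b_4^ay_\sigma^{-4}$ and $\frac1{16}Q^ay_*^{-2}$, together with the simple poles produced by $\varphi_4$. Pairing it with $\Theta'$ on $X_b$ gives
$$0=2\Bigl(4\sum_\sigma b_4^aa_4^b-\tfrac14Q^a\kappa^b\Bigr)=-\frac{3\rho^2+1}{2(\rho^2-1)}\,Q^a\kappa^b.$$
So $\kappa^b=0$ and $Q^b\neq0$.

\emph{Order six.} Start again from $\Theta'$ on $X_a$. Now $\varphi_2,\varphi_3,\varphi_4$ are constant, and $\varphi_5$ has principal parts $b_4^bx_\sigma^{-4}$ and $\frac1{16}Q^bx_*^{-2}$ on $X_a$. Pairing $\varphi_6$ with $\Theta'$ on $X_b$ gives
$$0=6\sum_\sigma a_6^aa_6^b-\tfrac1{48}Q^aQ^b+\Bigl(4\sum_\sigma b_4^ab_4^b+\tfrac18Q^aQ^b\Bigr).$$
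This is a positive multiple of $Q^aQ^b$, a contradiction.

\subsection{Three Equal Moduli}

Suppose now that all three moduli are $1$, and scale so that $c_e=1$. Let $V_a,V_b\subset\bC^3$ be the spaces of first coefficients of holomorphic differentials at the nodes. Pairing $\varphi_1$ shows that $V_a$ and $V_b$ are orthogonal for the standard bilinear form. Three distinct points impose at least two conditions on the holomorphic differentials of a curve of genus at least two. So $\dim V_a=2$ and $g_b=1$.

Scale so that a differential $\Theta_b$ on $X_b$ has first coefficients $(1,1,1)$. Then $V_a=\{t:\sum t_e=0\}$.

\begin{lemma}
The part $X_b$ is the curve $\eta^3=p(\xi):=\xi^3+p_1\xi+p_0$, where $p$ has three distinct real roots $\xi_e$. The form $\omega$ is proportional to $d\xi/p$.
\end{lemma}

\begin{proof}
For a differential on $X_a$ with first coefficients $t$, we have $\varphi_1=t_ey^{-1}+l_e(t)y+\cdots$ on $X_b$. Pairing $\varphi_2$ with the differentials on $X_a$ shows that $l_e(t)=l(t)$ is independent of $e$. The residue theorem for $\varphi_1^2\omega$ gives $l(t)\sum r_et_e=0$ for all $t\in V_a$. Hence $l=0$.

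The functions $\varphi_1$ for a basis of $V_a$ embed $X_b$ as a plane cubic. Evaluate on them the binary cubic form that vanishes in the three asymptotic directions. Since $l=0$, the result has no poles, so it is constant. Therefore multiplication by a cube root of unity is an automorphism of $X_b$ fixing the nodes.

The form $\omega$ is the sum of an invariant form and a multiple of $\Theta_b$. This multiple is zero, since otherwise $\varphi_1$ would have nonzero constant terms in the flat coordinates. So $\omega$ descends to the quotient sphere. Choose the coordinate $\xi$ there so that the zero of $\omega$ is at infinity and the poles sum to zero. The residues have real ratios, so the poles are collinear, and we may take them to be real.
\end{proof}

Put $d_e=p'(\xi_e)$. We have $p_1<0$, $\sum\xi_e=0$ and $\sum\xi_e^2=-2p_1$. The sums $\sum\xi_e^n/d_e$ for $n=0,\dots,4$ are $0,0,1,0,-p_1$. Scale $\omega$ on each part separately so that its residues are $1/d_e$, and take $\Theta_b=\eta\omega$. Then
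$$\xi=\xi_e+d_e^2y^3+\cdots,\qquad\eta=d_ey(1+2\xi_ed_ey^3+\cdots),$$
and $\Theta_b$ has primitive $y+\frac12\xi_ed_ey^4+\cdots$. For a polynomial $\lambda$ of degree at most one,
$$\frac{\lambda(\xi)}\eta=\frac{\lambda(\xi_e)}{d_e}y^{-1}+n_e(\lambda)y^2+\cdots,\qquad n_e(1)=-2\xi_e,\quad n_e(\xi)=\xi_e^2+p_1.$$

Let $\Theta_\lambda$ be a differential on $X_a$ with first coefficients $\lambda(\xi_e)/d_e$. Its function $\varphi_1$ is $\lambda/\eta$. Its function $\varphi_2$ is constant on $X_a$, and there $\varphi_3=n_e(\lambda)x^{-2}+O(x^{-1})$. On the other hand, the function $\varphi_1$ of $\Theta_b$ has degree three on $X_a$. We write it as
$$f=x^{-1}+f_1x+f_2x^2+f_3x^3+\cdots,$$
where the $f_i$ depend on $e$. Pairing the function $\varphi_2$ of $\Theta_b$ with $\Theta_b$ gives $\sum f_1=0$.

\emph{Step 1: $g_a=2$.} Otherwise some nonzero differential on $X_a$ vanishes at all three nodes. After multiplying it by a power of $f$, we may assume that it still vanishes there and that its second coefficients $A_2$ are not all zero. The residue theorem for its product with $f^2$ gives $\sum A_2=0$. Pairing it with the function $\varphi_3$ of $\Theta_\lambda$ gives $\sum n_e(\lambda)A_2=0$ for both $\lambda=1$ and $\lambda=\xi$. These three equations force $A_2=0$, a contradiction.

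On $X_a$, put $z=1/f$ and $\xi=\Theta_\xi/\Theta_1$. The map $(\xi,z)$ is birational onto a curve of arithmetic genus two in $\bP^1\times\bP^1$, so it is an embedding. The equation of the image has the form
$$\Phi(\xi,z)=p(\xi)+z\Phi_1(\xi)+z^2\Phi_2(\xi)=0,\qquad\deg\Phi_i\leq3,$$
and $\Theta_\lambda=\lambda\,dz/\Phi_\xi$. The nodes are the points $(\xi_e,0)$.

\emph{Step 2: the first order in $z$.} Since $\sum A_2(\Theta_\lambda)=0$, we can write $A_2(\Theta_\lambda)=(M\lambda)(\xi_e)/d_e$, where $M$ is a linear operator on polynomials of degree at most one. Pair the function $\varphi_3$ of $\Theta_\lambda$ with $\Theta_\lambda$. The double and the simple poles contribute equally, by the residue theorem for $\varphi_2\,d\varphi_1$ on $X_b$. So $\sum n_e(\lambda)(M\lambda)(\xi_e)/d_e=0$.

If $\lambda=\lambda_0+\lambda_1\xi$ and $M\lambda=\mu_0+\mu_1\xi$, this reads $\lambda_1\mu_0=2\lambda_0\mu_1$. Hence $M1=2k$ and $M\xi=k\xi$ for some $k\in\bC$. Near the node $e$ we therefore have
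$$\xi=\xi_e(1-kz)+h_ez^2+\cdots,\qquad\Phi_\xi=d_e(1-2kz+O(z^2)).$$
Moreover $\omega=(1-2kz)\Theta_1/z$, because the two sides have the same residues and the same first coefficients.

\emph{Step 3: the second order in $z$.} Let $\alpha$ be the stable differential equal to $\xi\frac{1-kz}{1-2kz}\omega$ on $X_a$ and to $-\xi\omega$ on $X_b$. Its expansions are
$$\bigl(\xi_e+(k^2\xi_e+h_e)x^2+\cdots\bigr)\frac{dx}{d_ex}\qquad\text{and}\qquad-\Bigl(\frac{\xi_e}{d_e}+d_ey^3+\cdots\Bigr)\frac{dy}y.$$
From $\Theta_\lambda=\lambda z\omega/(1-2kz)$ and $z=x-f_1x^3+\cdots$ we find
$$d_eA_3(\Theta_1)=4k^2-f_1,\qquad d_eA_3(\Theta_\xi)=2k^2\xi_e+h_e-f_1\xi_e.$$
Pairing the function $\varphi_3$ of $\Theta_\lambda$ with $\alpha$ gives $\sum n_e(\lambda)(k^2\xi_e+h_e)/d_e=\frac13\sum d_eA_3(\Theta_\lambda)$. For $\lambda=1$ and $\lambda=\xi$ this becomes
$$\sum\frac{\xi_eh_e}{d_e}=-3k^2,\qquad 2p_1\sum\frac{h_e}{d_e}=-\sum f_1\xi_e.$$

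The residue theorem for $f^2\omega$ gives $\sum f_1/d_e=0$. Together with $\sum f_1=0$, this shows that $f_1=L\xi_e$ for a constant $L$. The second equation above then says $\sum h_e/d_e=L$, while the residue theorem for $f^2\alpha$ says $\sum h_e/d_e=-2L$. Thus $f_1=0$, and $h_e=-\gamma-3k^2\xi_e$ for a constant $\gamma$. By \eqref{invert}, $\Phi_\xi=d_e(1-2kz+O(z^3))$.

The expansions of $\xi$ and $\Phi_\xi$ to second order at the three nodes determine $\Phi_1$ and $\Phi_2$. We claim that
$$\Phi=(1+5k^2z^2)\xi^3+3\gamma z^2\xi^2+p_1(1-2kz)\xi+p_0(1-3kz-k^2z^2)+\gamma p_1z^2.$$
Indeed, substituting $\xi^*=\xi_e(1-kz-3k^2z^2+2k^3z^3)-\gamma z^2$ in this polynomial gives
\begin{equation}\label{subst}
\begin{aligned}
\Phi(\xi^*,z)&=2k\Delta z^3-E_ez^4+O(z^5),\\
\Phi_\xi(\xi^*,z)&=d_e(1-2kz)-(60k^4\xi_e^2+30k^2\gamma\xi_e+3\gamma^2)z^4+O(z^5),
\end{aligned}
\end{equation}
where $\Delta=\gamma p_1-4k^2p_0$ and $E_e=24k^4\xi_e^3+15k^2\gamma\xi_e^2+(4k^4p_1+3\gamma^2)\xi_e$.

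\emph{Step 4: the function $\varphi_4$ of $\Theta_b$.} By \eqref{subst}, we have $\xi=\xi^*-2k\Delta z^3/d_e+O(z^4)$ near the node $e$. Then \eqref{invert} gives $f_2=4k\Delta\xi_e/d_e^2$.

For $\Theta_b$, the function $\varphi_2$ is constant, and $\varphi_3$ has principal parts $f_2y^{-2}$ on $X_b$. So $\varphi_4$ has principal parts $\frac12\xi_ed_ex^{-4}+([y]\varphi_3)x^{-1}$ on $X_a$ and $f_3y^{-3}$ on $X_b$. We have $d_eA_4(\Theta_1)=8k^3-f_2$. The residue theorem for $\varphi_3\,d(1/\eta)$ gives $\sum([y]\varphi_3)/d_e=-4\sum\xi_ef_2$. Pairing $\varphi_4$ with $\Theta_1$ therefore yields
$$0=-\tfrac92\sum\xi_ef_2=-18k\Delta\sum\xi_e^2/d_e^2.$$
The roots are real, so $k\Delta=0$.

Now $\xi=\xi^*+E_ez^4/d_e+O(z^5)$. From \eqref{subst} and \eqref{invert} we get
$$d_eA_4(\alpha)=\frac{E_e}{d_e}-2k^2\gamma,\qquad 4d_ef_3=60k^4\xi_e^2+30k^2\gamma\xi_e+3\gamma^2-\frac{6\xi_eE_e}{d_e}.$$
Since $\sum\xi_eE_e/d_e=3\gamma^2-20k^4p_1$, we have $\sum d_ef_3=-\frac94\gamma^2$. Pairing $\varphi_4$ with $\alpha$ gives
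$$0=\tfrac12(3\gamma^2-20k^4p_1)+\tfrac94\gamma^2=\tfrac54(3\gamma^2-8k^4p_1).$$
If $k=0$, then $\gamma=0$, and $\Phi=p$ is reducible. If $k\neq0$, then $\gamma=4k^2p_0/p_1$, so $6p_0^2=p_1^3$. This is impossible because $p_0$ is real and $p_1<0$. The proof of Proposition~\ref{P2} is complete.\qed

\section{Case 3}\label{Case3}

\begin{proposition}\label{P3}
Case 3 does not occur.
\end{proposition}

\subsection{The Two Involutions}

Let $v$ be bivalent, and keep the notation of Lemma~\ref{bival}. If $p'$ and $q'$ were on different parts, both parts would be rational. But only one vertex of $\Gamma$ is not bivalent. So $p'$ and $q'$ lie on the four-valent part $X_0$, of genus $g_0$.

The function $u$ has degree two on $X_0$, and it takes the same value $u_1$ at the other two nodes $p_1,q_1$. Its covering involution $\iota_0$ therefore exchanges $p',q'$ and also $p_1,q_1$. As before, $\iota_0$ negates $\omega$, and $y_{q'}=y_{p'}\circ\iota_0$.

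\begin{lemma}
The vertex $v$ is the only bivalent vertex.
\end{lemma}

\begin{proof}
Another bivalent vertex $\tilde v$ would be attached at $p_1,q_1$, by cylinders of some modulus $m$. Its function $\tilde u$ has simple poles at $p_1,q_1$ and equal values at $p',q'$, so $\tilde u=c/(u-u_1)+\mathrm{const}$ with $c\neq0$. Start from the differential on $X_v$ that produces $u$. Its first poles on $X_{\tilde v}$ occur in $\varphi_{1+m}$. Pairing with the differential that produces $\tilde u$ gives $(\operatorname{Res}_{p_1}+\operatorname{Res}_{q_1})\,\tilde u\,du=2c\neq0$, a contradiction.
\end{proof}

So $p_1,q_1$ are the ends of a single cylinder $B$. Let $j$ be its modulus. Let $\zeta$ be the flat coordinate at $p_1$ with $u=u_1+\zeta+\cdots$. Use $\zeta\circ\iota_0$ at $q_1$, and let $\gamma\neq0$ be the constant in \eqref{plumb} for $B$.

We split the functions on $X_v$ and $X_0$ into even and odd parts, and record their expansions only at $p$, $p'$ and $p_1$. Then \eqref{rule} takes the following form.
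\begin{itemize}
\item A term $x^k$ at $p$ produces $y^{-k}$ at $p'$, and conversely. The parity is preserved if $k$ is even and reversed if $k$ is odd.
\item A term $\zeta^k$ of an even function produces $\gamma^k\zeta^{-k}$ in an even function. In an odd function it produces $-\gamma^k\zeta^{-k}$ in an odd function.
\end{itemize}

Write $X_0$ as a double cover branched at the roots of a monic polynomial $Q(u)$ of degree $2g_0+2$, and put $Y=(u-u_1)\sqrt Q$. There is a monic polynomial $P$ of degree $g_0+1$ with $P(u_1)\neq0$ and $-P\,du/Y=dy/y$. This form is proportional to $\omega$.

For $\deg R\leq g_0$, the form $\alpha_R=-R\,du/Y$ is a stable differential. It is holomorphic if $R(u_1)=0$. Its coefficient $A_k$ at $p'$ is $[y^k](R/P)$. Its first coefficient at $p_1$ is a fixed nonzero multiple of $(R/P)'(u_1)$. Write $u=y^{-1}+b_2y^2+b_3y^3+\cdots$. If $R/P=\sum\tilde A_ku^{-k}$, then
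\begin{equation}\label{AA}
A_k=\tilde A_k\ \ (k\leq3),\qquad A_4=\tilde A_4-b_2A_1,\qquad A_5=\tilde A_5-2b_2A_2-b_3A_1.
\end{equation}

If the odd part of $\varphi_\nu$ is regular at $p_1$, it vanishes there by \eqref{rule}, so it is $Y$ times a polynomial in $u$. Hence:
\begin{equation}\label{order}
\text{\emph{a nonzero odd part that is regular at $p_1$ has a pole of order $\geq g_0+2$ at $p'$.}}
\end{equation}

\subsection{Bounding the Genus}

\begin{lemma}\label{gv}
We have $g_v=1$ and $j\geq2$.
\end{lemma}

\begin{proof}
If $g_v\geq2$, take $\Theta$ on $X_v$ with $\varphi_0=x^2+O(x^3)$. Then $\varphi_2$ is odd with principal part $y^{-2}$. By \eqref{order}, $g_0=0$ and $\varphi_2=Y$. Since $Y=uP(1+O(u^{-3}))$ has no $y^{-1}$ term, $P=u$. Therefore
$$Y=y^{-2}-b_2y-2b_3y^2+\cdots,\qquad Y^2=u^4-6b_2u-8b_3.$$
Pairing $\varphi_4$ with $\Theta$ gives $b_3=0$. But then $Y^2$ has no root of multiplicity exactly two, whereas $u_1$ is such a root.

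So $g_v=1$. Let $\Theta_v$ be the differential on $X_v$ with $\varphi_0=x+\cdots$, so that $\varphi_1=u$. Suppose $j<2$. Then the even part of $\varphi_{1+j}$ on $X_0$ is $\gamma/(u-u_1)$, up to a constant. It produces the odd pole $\gamma x^{-1}$ in $\varphi_{2+j}$ on $X_v$. The only other possible source of an odd pole at this order is the odd part of $\varphi_j$ on $X_0$, which is zero. Pairing with $\Theta_v$ gives $\gamma=0$, a contradiction.
\end{proof}

For the rest of this subsection assume $g_0\geq1$. Let $U=x^{-1}+\beta_1x+\beta_2x^2+\cdots$ be the even function of degree two on $X_v$. Then $\Theta_v=(U-c)^{-1}dx/x$ for some $c$. If $c\neq0$, its function $\varphi_2$ contradicts \eqref{order}. So $c=0$, and $\Theta_v$ has primitive $x-\frac13\beta_1x^3-\frac14\beta_2x^4+\cdots$. The odd function $V=-Ux\,dU/dx$ satisfies
\begin{equation}\label{Xv}
V^2=U^4-4\beta_1U^2-6\beta_2U-8\beta_3.
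\end{equation}
Two special cases will matter.
\begin{itemize}
\item We have $\beta_2=0$ if and only if $x\mapsto-x$ extends to an automorphism of $X_v$.
\item If $\beta_1=\beta_3=0$, then $\beta_2\neq0$ and $X_v$ has an automorphism of order three fixing the nodes. Its spine consists of three saddle connections of equal length.
\end{itemize}

\begin{lemma}\label{alg}
Assume $g_0\geq1$.
\begin{enumerate}
\item[(a)] If $\beta_2\neq0$, then $P$ divides $u^3-9b_2$.
\item[(b)] If $\beta_1\neq0$, then $j=2$, $g_0=1$ and $P'(u_1)=0$.
\item[(c)] If $\beta_1=0$, then $j\geq4$. For a holomorphic $\alpha_R$, the odd part of $\varphi_4$ has principal part $\beta_3(A_1y^{-3}-A_2y^{-2}+A_3y^{-1})$ at $p'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\Theta_v$, the function $\varphi_2$ is constant, and $\varphi_3=b_2U^2+\mathrm{const}$ on $X_v$. So the odd part of $\varphi_4$ on $X_0$ has principal part $\beta_2(-\frac14y^{-4}+2b_2y^{-1})$ and is regular at $p_1$. Pairing with $\alpha_R$ gives $A_4=8b_2A_1$. By \eqref{AA}, $(u^3-9b_2)R/P$ has no $u^{-1}$ term whenever $\deg R<\deg P$. This means that $P$ divides $u^3-9b_2$.

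(b) For a holomorphic $\alpha_R$ we have $\varphi_1=A_1U$, and $\varphi_2$ has the odd pole $\beta_1A_1y^{-1}$ at $p'$. If $A_1\neq0$, then by \eqref{order} it also has a pole at $p_1$. So $j=2$, and $u_1$ is a simple root of $R$. If $g_0\geq2$, we could choose $R$ with $A_1\neq0$ and a double root at $u_1$. Hence $g_0=1$. Pairing $\varphi_2$ with $\alpha_1$, which has $A_1=0$, gives $P'(u_1)=0$.

(c) Up to constants, on $X_v$ we have $\varphi_1=A_1U$, $\varphi_2=\frac12A_2V$ and $\varphi_3=\frac13A_3U^3$. Here $V=x^{-2}-\beta_2x-2\beta_3x^2+\cdots$ and $[x]U^3=3\beta_3$. These functions produce no odd pole at $p'$ before order four, and they produce the stated one at order four. If $u_1$ is a simple root of $R$, the odd part of $\varphi_j$ has a simple pole at $p_1$. As $g_0\geq1$, it must also have a pole at $p'$. So $j\geq4$.
\end{proof}

\begin{lemma}\label{g0}
We have $g_0\leq1$.
\end{lemma}

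\begin{proof}
Suppose $g_0\geq2$, so that $\beta_1=0$. Apply Lemma~\ref{alg}(c) to $R=(u-u_1)^2u^{g_0-2}$. Then $\varphi_4$ is regular at $p_1$, and \eqref{order} gives $\beta_3=0$. Thus $\beta_2\neq0$, $g_0=2$ and $P=u^3-9b_2$. Rescale so that $\beta_2=\frac23$. By \eqref{Xv}, $U=x^{-1}(1+x^3)^{2/3}$, so
$$U=x^{-1}+\tfrac23x^2-\tfrac19x^5+\cdots,\qquad V=x^{-2}-\tfrac23x-\tfrac49x^4+\cdots.$$

Start from $\alpha_R$ with $R=u-u_1$. By \eqref{AA}, $\varphi_0=\frac12y^2-\frac13u_1y^3+\frac75b_2y^5+\cdots$. Ignoring constants and the poles at $p_1$ for the moment, we find the following.
\begin{itemize}
\item On $X_v$, $\varphi_2=\frac12V$ and $\varphi_3=-\frac13u_1U^3$.
\item On $X_0$, $\varphi_3=-\frac13u$, and there is no other pole before order six.
\item On $X_v$, $\varphi_5$ is even with principal part $\frac75b_2x^{-5}-\frac13b_2x^{-2}$. By the residue theorem for $\varphi_5\,dU$, its linear coefficient is $-\frac{11}9b_2$.
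\end{itemize}
The first pole at $p_1$ occurs in the odd part of $\varphi_j$, and it must be accompanied by an odd pole at $p'$. So $j\geq6$, and the list above is complete. The odd part of $\varphi_6$ has principal part $-\frac29y^{-4}-\frac13u_1y^{-3}-\frac{11}9b_2y^{-1}$ at $p'$.

Pair it with $\alpha_{\hat R}$, where $\hat R=A_1u^2+A_2u+A_3$ is arbitrary. Using $A_4=8b_2A_1$, we get
$$3b_2A_1+\tfrac13u_1A_3=c\bigl((2u_1P(u_1)-3u_1^4)A_1+(P(u_1)-3u_1^3)A_2-3u_1^2A_3\bigr),$$
where the constant $c$ comes from the pole at $p_1$. If $c=0$, then $b_2=u_1=0$, contradicting $P(u_1)\neq0$. Otherwise $P(u_1)=3u_1^3$, so $u_1\neq0$ and $9b_2=-2u_1^3$. The two sides are then nonzero multiples of $A_3-2u_1^2A_1$ and $A_3-u_1^2A_1$, a contradiction.
\end{proof}

Normalize the circumference of the two cylinders at $v$ to $1$, and let $w$ be the circumference of $B$. If $g_0=1$, no saddle connection lies on both boundaries of $B$, by the argument for Proposition~\ref{P1}. So in that case $w\leq1$.

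\begin{lemma}\label{nonsym}
Suppose $g_0=1$ and $\beta_2\neq0$. Then $j\geq4$. If $P$ has a double root, then $\beta_1=\beta_3=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{alg}(a), $P=u^2+au+a^2$ with $a^3=9b_2$. Suppose $j<4$. Then $j=2$, $\beta_1\neq0$ and $u_1=-a/2$. As $P(u_1)\neq0$, we may rescale so that $a=2$, $u_1=-1$ and $b_2=\frac89$.

For $\alpha_{u-u_1}$, the function $\varphi_2$ on $X_0$ is $\beta_1\sqrt Q/(u-u_1)$. Comparing its pole at $p_1$ with \eqref{rule} gives $\gamma=\beta_1Q(u_1)$. For $\Theta_v$, we have $\varphi_3=-\frac13\beta_1u^3+\gamma/(u-u_1)+\mathrm{const}$ on $X_0$. So $\varphi_4$ has the odd principal part $b_3x^{-3}+(\gamma-\beta_1b_3)x^{-1}$ on $X_v$, and pairing with $\Theta_v$ gives $\gamma=2\beta_1b_3$. Hence $Q(u_1)=2b_3$.

By \eqref{invert}, $Y^2=u^2P^2(1-6b_2u^{-3}-8b_3u^{-4}+\cdots)$, that is,
$$Y^2=u^6+4u^5+12u^4+\tfrac{32}3u^3-(\tfrac{16}3+8b_3)u^2+O(u).$$
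Half of the second derivative at $-1$ is $Q(u_1)=\frac{29}3-8b_3$. So $Q(u_1)=\frac{29}{15}$, and $w^2=P(u_1)^2/Q(u_1)=\frac{135}{29}>1$, a contradiction. Thus $j\geq4$ and $\beta_1=0$.

If $P$ has a double root, then $P=u^2$ and $u_1\neq0$. Pair the function $\varphi_4$ of $\alpha_{u-u_1}$ with $\alpha_{\hat R}$, where $\hat R=A_1u+A_2$ is arbitrary. By Lemma~\ref{alg}(c), we get $\beta_3u_1A_2+c(u_1A_1+2A_2)=0$ for a constant $c$. Hence $c=\beta_3=0$.
\end{proof}

\subsection{Transverse Cylinders}

Now $g_v=1$, $g_0\leq1$ and $j\geq2$. Let $C_+$ be the cylinder below the spine of $X_v$, and $C_-$ the one above it. Both $\iota_0$ and $\iota_v$ induce isometries $C_+\to C_-$ with derivative $-1$. By the sign in Lemma~\ref{bival}, they differ by a half turn.

The spine of $X_v$ has three or four saddle connections. Each is reversed by $\iota_v$, because the quotient of the spine is a tree with only one vertex of valence greater than one. Let $\sigma$ be the longest, and put $d=\frac12-|\sigma|\leq\frac14$. Call two points of $\bR/\bZ$ \emph{far} if their distance exceeds $d$.

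The quotient of the spine of $X_0$ by $\iota_0$ is a connected planar graph $G$ with two faces, so it has exactly one cycle. A root of $P$ of multiplicity $m$ gives a vertex of valence $2m+1$ if it is a root of $Q$, and of valence $2m+2$ otherwise. The other roots of $Q$ are the free ends of edges, which we call \emph{leaves}.

We identify the top of $C_-$ with $\bR/\bZ$. This circle runs around one face of $G$. The edges of the cycle give open arcs that are glued to $B$, which we call \emph{$B$-arcs}. A leaf in this face gives an arc whose \emph{center} is a regular fixed point of $\iota_0$. We use $\iota_0$ to identify the bottom of $C_+$ with the same circle.

\begin{lemma}\label{window3}
\begin{enumerate}
\item[(a)] Two points of $\bR/\bZ$ that are glued to each other along an edge of $G$ are not far. In particular, the arc of a leaf has length at most $d$.
\item[(b)] Let $I,I'$ be $B$-arcs. On a connected set of far pairs $(z,\hat z)\in I\times I'$, the sum $z+\hat z$ varies by at most $2w/(2+jw)$. In particular, the length $\ell$ of a $B$-arc satisfies $\ell-d\leq w/(2+jw)$.
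\item[(c)] Suppose $g_0=1$ and $\beta_2=0$, and let $I$ be a $B$-arc. At most one leaf has its center far from all points of a subinterval of $I$ of length greater than $w/(2+w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be the midpoint of $\sigma$ on the bottom of $C_-$. Consider a segment that crosses $\sigma$ at $c+\delta$ and has horizontal displacement $\vartheta$ in each of $C_\pm$. It starts at $\hat z=c-\delta+\frac12+\vartheta$ on the bottom of $C_+$, and it ends at $z=c+\delta+\vartheta$ on the top of $C_-$. Since $|\delta|<|\sigma|/2$, such a segment joins $\hat z$ to $z$ whenever these points are far. As the pair varies, $d\vartheta=(dz+d\hat z)/2$.

(a) If $z$ is glued to $\hat z$, the segment closes up, contradicting Lemma~\ref{cross}.

(b) Let $b(z)\in\bR/w\bZ$ be the position of $z$ on the bottom of $B$. The involution $\iota_0$ extends to $B$ as a rotation by $\pi$. So the segment closes up after crossing $B$ once if $b(z)+b(\hat z)+jw\vartheta$ equals a certain constant modulo $w$. This quantity changes by $1+jw/2$ times the change in $z+\hat z$. By Lemma~\ref{cross}, it cannot vary by more than $w$. For the last assertion take $I=I'$ and $\hat z-z$ slightly larger than $d$.

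(c) Since $\beta_2=0$, we may compose $\iota_v$ with the half turn of $X_v$. Then $\iota_0$ extends to an involution of $X$ that negates $\omega$. It has two fixed points on the core curve of $B$.

Let $\hat z$ be the center $W$ of a leaf, and let $z$ run over the given subinterval. The continued segment meets the core curve at $b(z)+jw\vartheta/2$. This changes at the rate $1+jw/4\geq1+w/2$, hence by more than $w/2$. So for some $z$ the segment hits a fixed point. Together with its image under the involution, it then forms a regular closed geodesic.

Let $\Theta$ be a nonzero holomorphic differential on $X_0$. By Lemma~\ref{cross}, the integral of $\Theta$ from $W$ to the node of $C_+$ is the negative of its integral from the node of $C_-$ to $B$ across $I$. The latter does not depend on $W$. If this held for two centers, $\Theta$ would have zero integral along a path between distinct points of the elliptic curve $X_0$. That is impossible.
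\end{proof}

\begin{proof}[Proof of Proposition~\ref{P3}]
\emph{Suppose $g_0=0$.} Then $G$ consists of a loop and at most two leaves, so there is a single $B$-arc. Let $\ell$ be its length. If no leaf lies in the face of $B$, then $w=\ell\geq\frac12$ by Lemma~\ref{window3}(a), so $\ell-d\geq w/2$. Otherwise $\ell\geq\frac34$, so $\ell-d\geq\frac12$. Both contradict Lemma~\ref{window3}(b), as $j\geq2$.

So $g_0=1$. All leaves lie outside the face of $B$, and $w<1$ is the total length of the $B$-arcs. By Lemma~\ref{window3}(b), each $B$-arc is shorter than $\frac12$. Since $\deg P=2$, there are one or two $B$-arcs.

\emph{Suppose there is one $B$-arc $I$.} We claim that one of the following holds:
\begin{enumerate}
\item[(i)] $P$ has a double root, and the complement of $I$ is filled by at most four leaves;
\item[(ii)] $d=\frac14$, and there are three consecutive leaves of length $\frac14$.
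\end{enumerate}
Indeed, if $P$ has distinct roots, the vertex on the cycle carries at most one leaf and an edge $e$ leading to the second vertex. Beyond $e$ there are at most three leaves, of total length $L$. The points glued along $e$ are separated by all lengths between $L$ and $L+2|e|$. By Lemma~\ref{window3}(a), either $L+2|e|\leq d$ or $L\geq1-d$. The first option gives $w\geq\frac12$, which is false. The second gives (ii).

Assume $\beta_2\neq0$. Then $d<\frac14$, since a spine with four equal saddle connections admits the half turn. So (i) holds, and Lemma~\ref{nonsym} gives $d=\frac16$. Then $w\geq\frac13$ and $w-d\geq w/2$, contradicting Lemma~\ref{window3}(b).

Assume $\beta_2=0$, and put the midpoint of $I$ at $0$. In both (i) and (ii) the leaves cover $[\frac14,\frac34]$. So one leaf has its center in $[\frac14,\frac12)$ and another has its center in $(\frac12,\frac34]$. Each of these centers is far from one half of $I$. Since $w/2>w/(2+w)$, this contradicts Lemma~\ref{window3}(c).

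\emph{Suppose there are two $B$-arcs $I_1,I_2$}, of lengths $\ell_1\leq\ell_2$. They are separated by two gaps, each filled by one or two leaves. Let the lengths in cyclic order be $\ell_1,G_1,\ell_2,G_2$, so that $G_i\leq\frac12$ and hence $\ell_2+G_i\geq\frac14$. Since $\ell_2<\frac12$, we may assume after a reflection that $\ell_1+G_2\geq\frac14$. Put $\epsilon=\max(0,\frac14-\ell_1-G_1)$.

Consider the convex set of pairs in $I_1\times I_2$ whose difference lies in $(\frac14,\frac34)$. Its closure contains the pair of right endpoints. It also contains the pair of left endpoints with the second point moved right by $\epsilon$. So Lemma~\ref{window3}(b) gives $w-\epsilon\leq2w/(2+jw)$, that is,
$$\epsilon\geq\frac{jw^2}{2+jw}>0.$$
Now $\ell_2=\frac34+\epsilon-G_2\geq\frac14+\epsilon$. Lemma~\ref{window3}(b) for $I_2$ gives $\epsilon\leq w/(2+jw)$, so $jw\leq1$. Also $\epsilon<w-\frac14$, which gives $w(8-j)>2$. Hence $j<\frac83$. By Lemmas~\ref{alg} and \ref{nonsym}, $j=2$ and $\beta_2=0$. It follows that $\frac13<w\leq\frac12$ and $\epsilon>\frac1{12}$.

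Put $I_2=(0,\ell_2)$. It is followed by the gap $[\ell_2,\frac34+\epsilon]$. This gap is longer than $\frac14$, so it consists of two leaves, with centers $W<W'$. The first leaf has length at least $\frac12+\epsilon-\ell_2$. Therefore
$$W-\tfrac14\geq\tfrac12(\ell_2+\epsilon)\geq\tfrac18+\epsilon>\tfrac15,$$
and $W$ is far from the subinterval $(0,W-\frac14)$ of $I_2$. Since $\frac58+\epsilon\leq W'<\frac34+\epsilon$, the center $W'$ is far from the subinterval $(\epsilon,\epsilon+\frac14)$. As $w/(2+w)\leq\frac15$, this contradicts Lemma~\ref{window3}(c).
\end{proof}

This completes the proofs of Theorems~\ref{Tech} and \ref{Main}.

\begin{remark}
In genus three, Case 3 is treated in \cite[\S7]{ABN} by exhibiting a nonzero term in a period. The plumbing coordinates used there let the modulus of the elliptic part vary with the parameter, and we do not see why this variation cannot cancel that term. In flat coordinates, the corresponding condition is the vanishing of the linear term of $u$ in Lemma~\ref{bival}, which is not contradictory by itself. For this reason we have included the case $g_0=0$ above.
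\end{remark}

\end{document}
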